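\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\hmi}{\operatorname{hmi}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\lSFT}{\operatorname{lSFT}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Gr}{\operatorname{Gr}}
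\newcommand{\ord}{\operatorname{ord}}
\newcommand{\reg}{\mathrm{reg}}

\title[Monodromy and purity of the discriminant]{Monodromy of smoothings\\
and purity of the discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32S30 (primary); 14B07, 32S40, 53D35 (secondary)}
\keywords{Smoothing of singularities, symplectic monodromy, discriminant,
minimal log discrepancy, dual defect}

\begin{document}

\begin{abstract}
We prove that the symplectic monodromy of a $\QQ$-Gorenstein smoothing of a
normal isolated singularity of dimension two or three has infinite order.
The singularity need not be a complete intersection or weighted homogeneous.
It follows that the discriminant of a $\QQ$-Gorenstein family of such
singularities, with smooth general fibre and smooth or klt base, is a
hypersurface. Both statements fail in dimension four. In any dimension $d$,
finite order forces the minimal log discrepancy to lie between $d/2$ and
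$d-k/2$, where $k$ is the top degree of the rational cohomology of the Milnor
fibre. Linear sections of Grassmannian cones attain both bounds. The proof
applies McLean's formula for minimal discrepancies to the total space after
a base change of large degree.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A singular fibre of a flat family can be isolated even when the base has
dimension greater than one. This does not happen for isolated complete
intersection singularities, whose discriminant is a hypersurface
\cite[Ch.~4]{Loo84}. The symplectic monodromy gives a stronger reason. A
smoothing of such a singularity can be perturbed to one with only nodal
singular fibres, so its monodromy is a nonempty product of right-handed Dehn
twists. Barth, Geiges and Zehmisch proved that such a product has infinite
order \cite{BGZ19}. A loop around an isolated singular fibre would instead
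be contractible.

Outside complete intersections the perturbation is not available. A
smoothing component may contain no nodal fibre, and its Milnor fibre may be
a rational homology ball. There are then two questions. Must the monodromy
still have infinite order, and must the discriminant still be a
hypersurface? For $\QQ$-Gorenstein smoothings we answer both affirmatively
in dimensions two and three. Four is the first dimension in which the
answers are negative.

\subsection{The monodromy theorem}
Let $(X,p)$ be a normal isolated complex singularity of dimension $d\ge2$,
with $p$ a singular point. A \emph{smoothing} is a flat germ
$f:(\cX,p)\to(\CC,0)$ with central fibre $X$ and smooth noncentral fibres.
Its Milnor fibre $M$ is a Liouville domain. Parallel transport around the
origin defines the \emph{symplectic monodromy}
\[
 \varphi\in\pi_0\Symp_c(M),
\]
where the subscript means that symplectomorphisms are the identity near
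$\partial M$. The construction is recalled in Section~\ref{sec:definition}.

Our standing hypothesis is that $c_1(M)$ is torsion. This holds when the
smoothing is $\QQ$-Gorenstein, that is, when $K_{\cX}$ is $\QQ$-Cartier. In
particular it holds for every smoothing of a Gorenstein singularity. We
write $\mld(X,p)$ for the infimum of the log discrepancies of the divisors
over $X$ with centre $p$. Its value at a smooth point is $d$.

\begin{thmletter}[finite monodromy]\label{thm:A}
Suppose that $c_1(M)$ is torsion and that $\varphi$ has finite order. Let
$k$ be the largest integer with $H^k(M;\QQ)\ne0$. Then $X$ is
$\QQ$-Gorenstein and
\begin{equation}\label{eq:main}
 \frac d2\ \le\ \mld(X,p)\ \le\ d-\frac k2 .
\end{equation}
\end{thmletter}

Thus $X$ is canonical, and it is terminal if $d\ge3$. If the Milnor number
$b_d(M)$ is nonzero, the two bounds agree.

\begin{thmletter}[infinite order]\label{thm:B}
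The monodromy $\varphi$ has infinite order in each of the following cases.
\begin{enumerate}
\item $d\le3$ and $c_1(M)$ is torsion.
\item $d$ is odd, $X$ is Gorenstein, and $b_d(M)\ne0$.
\end{enumerate}
\end{thmletter}

Part (1) assumes nothing about the homology of $M$. It applies when
$\varphi$ acts trivially on homology, and to every rational homology ball
smoothing of a normal surface singularity.

\subsection{Purity of the discriminant}
The \emph{critical locus} of a flat morphism is the set of points at which
the morphism is not smooth.

\begin{thmletter}[purity]\label{thm:C}
Let $F:\cY\to S$ be a flat morphism of complex varieties, where $S$ is klt
and $K_{\cY}$ is $\QQ$-Cartier. Suppose that the fibres are normal of
dimension $d\ge2$ with isolated singularities, and that the general fibre is
smooth.
\begin{enumerate}
\item If $d\le3$, every irreducible component of the critical locus has
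dimension $\dim S-1$.
\item For arbitrary $d$, if $y$ is a general point of a component of
smaller dimension, then the fibre through $y$ has minimal log discrepancy at
least $d/2$ at $y$.
\end{enumerate}
\end{thmletter}

The condition on $K_{\cY}$ is automatic when the fibres are Gorenstein. For
example, consider a proper flat family of Gorenstein threefolds with
isolated singularities over a smooth connected base. If some member is
smooth, then the singular members are parametrized by a divisor, possibly
empty.

\subsection{Examples and the range of the hypotheses}

\begin{thmletter}[sharpness]\label{thm:D}
For every positive multiple $d$ of four there is a flat family of normal
Gorenstein $d$-folds over $\CC^3$ whose critical locus is a single point
$p$. The central fibre $X$ satisfies $\mld(X,p)=d/2$. Every line through the
origin of $\CC^3$ induces a smoothing of $X$ with $\varphi=1$.
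\end{thmletter}

These families come from the classical dual defect of the Grassmannians
$\Gr(2,2j+1)$. Table~\ref{tab:scope} summarizes the results for a smooth
base.

\begin{table}[htbp]
\centering
\caption{Smoothings of normal isolated singularities of dimension $d$.}
\label{tab:scope}
\small
\begin{tabular}{@{}lll@{}}
\toprule
Class & Infinite order and purity & Reference\\
\midrule
Complete intersections & hold & \cite{BGZ19,Loo84}\\
$\QQ$-Gorenstein, $d=2,3$ & hold & Theorems~\ref{thm:B} and~\ref{thm:C}\\
Gorenstein, $d=4$ & can fail & Theorem~\ref{thm:D}\\
Not $\QQ$-Gorenstein, $d=2$ & can fail & Section~\ref{sec:scroll}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Earlier work}
Seidel proved that the monodromy has infinite order for weighted homogeneous
hypersurface singularities whose weights do not sum to one \cite{Sei00}. For
a smoothing obtained by sweeping out a cone, the monodromy is a fibered Dehn
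twist. These twists were studied by Biran and Giroux, and by Chiang, Ding
and van Koert, who gave numerical criteria for their nontriviality
\cite{CDvK14}. For surfaces, Konno, Lin, Mukherjee and
Mu\~noz-Ech\'aniz use gauge theory to prove the stronger property of
infinite order in the smooth mapping class group for classes of weighted
homogeneous singularities \cite{KLMM}. The classical purity theorems for
families of curves are due to Dolgachev, Ramanujam and Moret-Bailly
\cite{Dol69,Ram70,MB85}.

Theorem~\ref{thm:A} is a local counterpart of a result of Ein \cite{Ein86}.
A nonlinear projective $n$-fold of dual defect $\delta>0$ is covered by
lines of anticanonical degree $(n+\delta+2)/2$. Integrality of this number
gives Landman's parity theorem, just as Theorem~\ref{thm:B}(2) follows from
\eqref{eq:main}. The symplectic topology of defective manifolds was
developed by Biran and Jerby \cite{BJ13}.

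\subsection{The method}
If $\varphi^m=1$, the link of the total space $\cX_m$ of the degree-$m$ base
change is an open book with trivial monodromy. It therefore bounds the
product of $M$ with a disc. This way of using trivial monodromy goes back to
Giroux's theory of open books \cite{Gir02} and is also the starting point in
\cite{CDvK14,BGZ19}. The Reeb dynamics on the boundary of such a product is
governed by the Morse theory of $M$, as in M.-L.~Yau's work on subcritical
contact manifolds \cite{Yau04}.

The main external input is McLean's theorem, which recovers the minimal
discrepancy of a singularity from the Reeb dynamics on its link
\cite{McL16}. Li and Zhou use a related comparison for cones at infinity of
$\CC^n$ \cite{LZ}. We apply McLean's theorem to $\cX_m$. A bound for one
total space does not bound the discrepancies of its central fibre, since a
smooth total space can have an arbitrarily bad fibre. But $m$ may be any
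multiple of the order of $\varphi$, and for large $m$ the discrepancies of
$X$ appear among those of $\cX_m$.

Section~\ref{sec:link} identifies the link, and Section~\ref{sec:reeb}
estimates its Reeb indices. Section~\ref{sec:proofs} proves
Theorems~\ref{thm:A}--\ref{thm:C}. Section~\ref{sec:examples} contains the
examples. We do not classify the smoothings of finite monodromy in dimension
at least four, and we make no assertion about the order of $\varphi$ in the
smooth mapping class group.

\section{Trivial monodromy and the link of the total space}\label{sec:link}

\subsection{The monodromy of a deformation}\label{sec:definition}
We use the sign of $d^c$ for which $dd^c|x|^2$ is a positive form. Let
$F:(\cY,p)\to(S,0)$ be a flat deformation of $X$ over a normal base, with
smooth general fibre. Embed $\cY$ in $\CC^N\times S$ over $S$, with $p$ at
the origin, and put
\[
 \rho=|x|^2,\qquad \lambda=d^c\rho .
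\]
Choose $\varepsilon>0$ so that $\rho$ has no critical point on
$X\cap\{0<\rho\le2\varepsilon\}$. After shrinking $S$, the critical locus of
$F$ in $\{\rho\le2\varepsilon\}$ is finite over $S$ and lies in
$\{\rho<\varepsilon/4\}$. Its image is the local discriminant $D\subset S$.
For $s\notin D$ the set
\[
 M_s=F^{-1}(s)\cap\{\rho\le\varepsilon\}
\]
is a Liouville domain with Liouville form $\lambda$.

The boundary can be trivialized over all of $S$, including $D$. Put
$L=X\cap\{\rho=\varepsilon/2\}$. For small $s$, a fixed tubular retraction
in $\CC^N$ identifies $F^{-1}(s)\cap\{\rho=\varepsilon/2\}$ with $L$, and
the two contact forms are close. Apply Gray's theorem to the segment joining
them, and correct the conformal factor by the Liouville flow. This gives
embeddings
\[
 j_s:L\longrightarrow F^{-1}(s)\cap\{\varepsilon/4<\rho<3\varepsilon/4\},
 \qquad j_s^*\lambda=\lambda|_L .
\]
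They depend smoothly on $s$ over $S_{\reg}$ and along every holomorphic arc
in $S$. Let $M_s^\circ\subset M_s$ be the region bounded by $j_s(L)$. The
Liouville flow extends $j_s$ to a collar on which $\lambda$ is independent
of $s$.

Moser's theorem, relative to these collars, gives a homomorphism
\begin{equation}\label{eq:monodromy}
 \pi_1(S_{\reg}\setminus D,s)\longrightarrow
 \pi_0\Symp_c(M_s^\circ)\cong\pi_0\Symp_c(M_s).
\end{equation}
The last map is an isomorphism because the Liouville flow compresses $M_s$
into $M_s^\circ$. For a smoothing, $\varphi$ is the image of the positive
generator. The construction commutes with base change. In particular the
smoothing
\[
 \cX_m=\{(x,s)\in\cX\times\CC: f(x)=s^m\}\longrightarrow\CC,
 \qquad (x,s)\longmapsto s,
\]
has central fibre $X$, Milnor fibre $M$ and monodromy $\varphi^m$. The space
$\cX_m$ is smooth away from $p$. It is normal because its Cartier divisor
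$X$ is normal.

Both $L$ and $M$ are connected. We also use the following fact.

\begin{recollection}[Greuel--Steenbrink \cite{GS83}]\label{rec:GS}
The Milnor fibre of a smoothing of a normal isolated singularity satisfies
$H^1(M;\QQ)=0$.
\end{recollection}

\subsection{The product filling}
For a Liouville domain $M$, let $\Sigma(M)$ be the contact boundary of the
product of $M$ with a closed disc, with corners rounded. Up to
contactomorphism it depends only on the Liouville deformation class of $M$.

The next proposition is an instance of the compatibility of Milnor open
books with canonical contact structures \cite{Gir02,CNP06}. We give a direct
proof for the monodromy defined by \eqref{eq:monodromy}.

\begin{proposition}\label{prop:product}
If $\varphi=1$, the link of $(\cX,p)$ is contactomorphic to $\Sigma(M)$.
\end{proposition}

\begin{proof}
Write $t$ for the parameter and put $\sigma=d^c|t|^2$. Let $R$ be the radial
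Liouville field of $\sigma$ on $\CC$. For small $\eta>0$ set
\[
 \cN=\cX\cap\{\rho\le\varepsilon,\ |t|\le\eta\}.
\]
Away from $p$ the tangent bundle is the sum of the vertical bundle and its
$d\lambda$-orthogonal complement. Let $Z$ be the fibrewise Liouville field
of $\lambda$, and let $R^h$ be the horizontal lift of $R$. The splitting is
also orthogonal for $d(\lambda+K\sigma)$. Hence, as $K\to\infty$, the
Liouville field of $\lambda+K\sigma$ converges to $Z+R^h$, uniformly on
compact sets not containing $p$.

On the collar $\{\varepsilon/4\le\rho\le\varepsilon\}$ there are constants
$c,C>0$ with $Z\rho\ge c$ and $|R^h\rho|\le C|t|$. Choose $\eta<c/C$, so
that
\begin{equation}\label{eq:collar}
 (Z+R^h)\rho>0\qquad\text{on the collar}.
\end{equation}
Round the corner of $\partial\cN$ to a hypersurface
$\Sigma=\{h(\rho,|t|^2)=0\}$. We require the partial derivatives of $h$ to
be nonnegative and not both zero along $\Sigma$. We also require that, near
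$\Sigma$, one has $h=|t|^2-\eta^2$ where $\rho\le3\varepsilon/4$ and
$h=\rho-\varepsilon$ where $|t|\le\eta/2$. By \eqref{eq:collar}, $Z+R^h$
points outward along $\Sigma$. Thus $\lambda+K\sigma$ is a contact form on
$\Sigma$ for large $K$.

We first identify this contact manifold with the link. On a sufficiently
small punctured neighborhood of $p$, the function $\rho_K=\rho+K|t|^2$ has
no critical point for any $K>0$. Otherwise the curve selection lemma would
give a real analytic curve from $p$ at each point of which
$d\rho+K\,d|t|^2=0$ for some $K>0$. Along such a curve, near $p$, both
$\rho$ and $|t|^2$ are nondecreasing and one of them has positive
derivative. This is a contradiction. We take $\varepsilon$ and $\eta$ small
enough that $\cN$ lies in this neighborhood. The Liouville field of
$\lambda+K\sigma=d^c\rho_K$ is a gradient field of $\rho_K$. Its backward
flow therefore carries $\Sigma$ contactomorphically onto a small level set
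of $\rho_K$. That level set is the link for the embedding $(x,\sqrt K\,t)$.

Now use $\varphi=1$. Over the annulus $\eta/4\le|t|\le\eta$ there is a
smooth family of symplectomorphisms $\Psi_t:M^\circ\to M_t^\circ$ which
agree with the collar identifications near the boundary. By
Recollection~\ref{rec:GS} and connectedness of $L$,
\[
 \Psi_t^*\lambda=\lambda+dg_t,
\]
where $g_t$ vanishes near $\partial M^\circ$. Cut off $g_t$ by a function of
$|t|$ which equals one for $|t|\ge\eta/2$ and zero for $|t|\le\eta/3$. This
extends the family of domains $M^\circ_t$ over the whole disc. Attach to it
the original outer collars $M_t\setminus M_t^\circ$, which are smooth also
for $t=0$. The result is a smooth bundle $\cN'$ of Liouville domains over
the disc, equal to $\cN$ near $\Sigma$. By a partition of unity, its
fibrewise Liouville forms are induced by a one-form $\lambda'$ which equals
$\lambda$ near $\Sigma$ and on $\{\rho\ge3\varepsilon/4\}$.

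Pull back $(\cN',\lambda')$ by $t\mapsto ut$, for $0\le u\le1$. The same
equation $h=0$ defines a hypersurface $\Sigma_u$ in the pullback. On
$\{\rho\ge3\varepsilon/4\}$ the new value of $(Z+R^h)\rho$ at $t$ is the old
value at $ut$, so \eqref{eq:collar} persists there. Consequently, for one
sufficiently large $K$, adding $K\sigma$ to the pulled-back form gives a
contact form on every $\Sigma_u$. For $u=0$ the bundle is the product of the
disc with the central fibre of $\cN'$, which is a Liouville deformation of
$M$. Gray's theorem gives $\Sigma=\Sigma_1\cong\Sigma_0\cong\Sigma(M)$.
\end{proof}

\section{Reeb orbits on the boundary of a product}\label{sec:reeb}

\subsection{The highest minimal index}
Let $(\Sigma,\xi)$ be a closed cooriented contact manifold of dimension
$2n-1$, with $H^1(\Sigma;\QQ)=0$ and $c_1(\xi)$ torsion. A power of
$\det\xi$ has a trivialization, unique up to homotopy. It assigns a rational
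Conley--Zehnder index $\CZ(\gamma)$ to every closed Reeb orbit, with the
Robbin--Salamon convention for degenerate orbits. If $P_\gamma$ is the
linearized return map on $\xi$, McLean defines
\[
 \lSFT(\gamma)=\CZ(\gamma)-\tfrac12\dim\ker(P_\gamma-1)+n-3,
 \qquad
 \hmi(\Sigma)=\sup_\alpha\,\inf_\gamma\,\lSFT(\gamma).
\]
Here $\alpha$ ranges over the contact forms for $\xi$, and $\gamma$ over the
closed Reeb orbits of $\alpha$. The index $\lSFT$ is lower semicontinuous
under smooth convergence of forms and orbits \cite[\S4]{McL16}.

\begin{recollection}[McLean {\cite[Thm.~1.1]{McL16}}]\label{rec:McLean}
Let $(V,p)$ be a normal isolated singularity whose link $\Sigma$ has
$H^1(\Sigma;\QQ)=0$ and torsion first Chern class. If $\hmi(\Sigma)\ge0$,
then $V$ is $\QQ$-Gorenstein and
\[
 \hmi(\Sigma)=2\bigl(\mld(V,p)-1\bigr).
\]
\end{recollection}

McLean's statement uses the numerically defined minimal discrepancy. It
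says that $\hmi$ is twice this number when the number is nonnegative, and
that $\hmi$ is negative otherwise. In the nonnegative case $V$ is
$\QQ$-Gorenstein by \cite[Cor.~5.17]{BFFU15}, as noted in
\cite[\S1]{McL16}. The theorem applies to analytic germs because isolated
singularities are algebraic \cite[Thm.~3.8]{Art69}.

For the rest of this section, $M$ is a connected Stein domain of complex
dimension $d\ge2$ with $H^1(M;\QQ)=0$ and $c_1(M)$ torsion. Let $W$ be its
product with a disc, and put $n=d+1$. Since $W$ has the homotopy type of a
complex of dimension at most $d$, duality gives $H^j(W,\partial W;\ZZ)=0$
for $j\le d+1$. Thus $H^1(\Sigma(M);\QQ)=0$, and $\hmi(\Sigma(M))$ is
defined. We compute indices with a trivialization of a power of the
canonical bundle of $M$ and the constant trivialization on the disc.

\subsection{The lower bound}
The next estimate concerns all closed orbits of a single contact form,
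without a bound on their periods.

\begin{proposition}\label{prop:lower}
One has $\hmi(\Sigma(M))\ge d$.
\end{proposition}

\begin{proof}
Choose a strictly plurisubharmonic Morse function $\psi:M\to[0,1]$ with
regular level $\partial M=\psi^{-1}(1)$. Its critical points have index at
most $d$. On $M\times\CC$, with $z=re^{i\theta}$, put
\[
 \Lambda=d^c\psi+\tfrac12r^2d\theta,\qquad
 H=\psi+\pi\nu r^2,\qquad \nu>0 .
\]
The hypersurface $\Sigma_\nu=\{H=1\}$ is transverse to the Liouville field
$Y$ of $\Lambda$ and is contactomorphic to $\Sigma(M)$. The Reeb field of
$\Lambda|_{\Sigma_\nu}$ is a positive multiple of the Hamiltonian field
\[
 X_H=X_\psi+2\pi\nu\,\partial_\theta .
\]
Every closed Reeb orbit $\gamma$ is therefore a reparametrization of a
closed orbit $(x(\tau),z(\tau))$ of $X_H$, of some period $T>0$.

By compactness of $M$ there is $T_0>0$, independent of $\nu$, such that
every periodic orbit of $X_\psi$ of period at most $T_0$ is constant.
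Decrease $T_0$ so that, at each critical point $x$ and for each
$0<T\le T_0$, the linearized flow of $X_\psi$ on $[0,T]$ is nondegenerate.
Its Conley--Zehnder index is then half the signature of the Hessian, namely
$d-\operatorname{ind}(x)$.

Suppose first that $T\le T_0$. Then $x$ is a critical point, $z\ne0$, and
$j=\nu T$ is a positive integer. Along $\gamma$ the contact hyperplane is
$T_xM$, on which the linearized flow is that of $X_\psi$. The complementary
complex line is trivialized by $Y$, which turns $j$ times relative to the
constant frame of $\CC$. Thus $\gamma$ is nondegenerate and
\[
 \CZ(\gamma)=2j+d-\operatorname{ind}(x)\ge2,
 \qquad \lSFT(\gamma)=\CZ(\gamma)+d-2\ge d .
\]

For $T>T_0$ we use the mean index $\bar\mu$ of a symplectic path
\cite{SZ92}. It is continuous, invariant under conjugation and additive
under direct sums. For a path in $\mathrm{Sp}(2d)$ it differs from $\CZ$ by
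at most $d$. These properties also hold for rational indices, which are
defined by taking a direct sum of copies of the path and dividing by the
number of copies.

The linearized flow of $X_H$ preserves the flag
$\RR X_H\subset T\Sigma_\nu\subset T(M\times\CC)$. It acts trivially on the
first and last graded pieces, and by the linearized Reeb flow on the middle
one. Conjugate by a symplectic rescaling of $X_H$ and $Y$ and pass to the
block diagonal limit. This shows that $\bar\mu(\gamma)$ is the mean index of
the full linearized flow. Hence
\[
 \bar\mu(\gamma)=2\nu T+\bar\mu(x),
\]
where $\bar\mu(x)$ is the mean index of the orbit of $X_\psi$.

The quotient $\bar\mu(x)/T$ is the average rate of rotation of the squared
determinant of a Lagrangian plane transported by that flow. The bundle of
Lagrangian Grassmannians over $M$ is compact, so this rate is bounded by a
constant $C$ independent of $\nu$ and of the orbit. For $2\nu>C$ we obtain
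\[
 \lSFT(\gamma)\ge\bar\mu(\gamma)-d-d+(d-2)\ge(2\nu-C)T_0-d-2 .
\]
The right side is at least $d$ when $\nu$ is large. For such a value of
$\nu$ every closed Reeb orbit has $\lSFT\ge d$.
\end{proof}

\subsection{The upper bound}
We use rational symplectic homology, restricted to orbits contractible in
$W$ and graded by the Conley--Zehnder index. For these orbits the grading
agrees with the index above, since the trivialization extends over $W$.

\begin{recollection}\label{rec:SH}
A subcritical Stein domain $W$ of complex dimension $n$ has $SH_*(W)=0$
\cite{Cie02}. Viterbo's exact sequence \cite{Vit99} therefore gives
\[
 SH^+_j(W)\cong H^{n+1-j}(W;\QQ).
\]
For a nondegenerate boundary form, $SH^{+,<A}_*$ is computed by a complex
with two generators, of degrees $\CZ(\gamma)$ and $\CZ(\gamma)+1$, for each
closed Reeb orbit $\gamma$ of period less than $A$ that is contractible in
$W$ \cite{BO09}.
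\end{recollection}

\begin{proposition}\label{prop:upper}
If $H^k(M;\QQ)\ne0$, then $\hmi(\Sigma(M))\le2d-k$.
\end{proposition}

\begin{proof}
Put $j=d+2-k$. Then $SH_j^+(W)\ne0$. Let $\alpha$ be any contact form on
$\Sigma(M)$, and let $W_\alpha$ be the domain in the completion of $W$ with
boundary form $\alpha$. A nonzero class of $SH^+_j(W_{2\alpha})$ comes from
$SH_j^{+,<A}(W_{2\alpha})$ for some finite $A$.

Choose nondegenerate forms $\alpha_i<2\alpha$ converging smoothly to
$\alpha$. The transfer map for $W_{\alpha_i}\subset W_{2\alpha}$ respects
the action filtration and is an isomorphism on the unfiltered groups. Thus
$SH_j^{+,<A}(W_{\alpha_i})\ne0$. It follows that $\alpha_i$ has a closed
orbit $\gamma_i$ of period less than $A$ with $\CZ(\gamma_i)\le j$, and so
\[
 \lSFT(\gamma_i)\le j+d-2=2d-k .
\]
The periods are also bounded away from zero. A subsequence of the $\gamma_i$
therefore converges to a closed orbit $\gamma$ of $\alpha$. Lower
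semicontinuity gives $\lSFT(\gamma)\le2d-k$.
\end{proof}

\section{Base change and the proofs of the theorems}\label{sec:proofs}

\subsection{Discrepancies after base change}
Write $A$ for log discrepancy, with the space or pair as a subscript.

\begin{lemma}\label{lem:basechange}
Let $f:\cX\to\CC$ be a $\QQ$-Gorenstein smoothing of $X$.
\begin{enumerate}
\item If $E$ is a divisor over $X$ with centre $p$, then
$\mld(\cX_m,p)\le A_X(E)+1$ for all large $m$.
\item If $X$ is klt, then $\mld(\cX_m,p)=\mld(X,p)+1$ for all large $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cover $\pi:\cX_m\to\cX$ satisfies
\begin{equation}\label{eq:crepant}
 K_{\cX_m}+X=\pi^*(K_{\cX}+X).
\end{equation}
Take a log resolution of $(\cX,X)$ which is an isomorphism away from $p$ and
whose fibre over $p$ is a divisor $\bigcup_iG_i$. Let $\widetilde X$ be the
strict transform of $X$, and put
\[
 b_i=A_{\cX,X}(G_i),\qquad c_i=\ord_{G_i}(f)>0 .
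\]
By adjunction, each component of $G_i\cap\widetilde X$ has log discrepancy
$b_i$ over $X$.

For (1), choose the resolution so that $E$ is a divisor on $\widetilde X$.
It is then a component of some $G_i\cap\widetilde X$, and $b_i=A_X(E)$. At a
general point of $E$ there are coordinates $(y,e,\ldots)$ with
\[
 \widetilde X=\{y=0\},\qquad G_i=\{e=0\},\qquad f=y\,e^{c_i}.
\]
For $m\ge c_i$ pass to the birational chart $y=y'e^{m-c_i}$. Since
\[
 \frac{dy}{y}\wedge\frac{de}{e}=\frac{dy'}{y'}\wedge\frac{de}{e},
\]
the divisor $\{e=0\}$ in this chart has log discrepancy $b_i$ for the pair
$(\cX,X)$. Moreover $f=y'e^m$. Over $y'\ne0$ the normalization of $s^m=f$ is
the \'etale cover $u^m=y'$, with $s=ue$. By \eqref{eq:crepant}, the divisor
$\{e=0\}$ on this cover has log discrepancy $b_i$ for $(\cX_m,X)$. The
equation $s$ of $X$ vanishes on it to order one. Its log discrepancy for
$\cX_m$ is consequently $b_i+1$, and its centre is $p$.

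For (2), the minimal log discrepancy of a klt germ is attained, so (1) gives
one inequality. The pair $(\cX,X)$ is plt by inversion of adjunction
\cite[Thm.~5.50]{KM98}. Hence all $b_i$ are positive. Let $G$ be a divisor
over $\cX_m$ with centre $p$, and let $w$ be the restriction of $\ord_G$ to
$\cX$. This is an integer-valued valuation with $w(f)=m\ord_G(s)\ge m$, and
\[
 A_{\cX_m}(G)=A_{\cX,X}(w)+\ord_G(s)\ge\sum_i b_i\,w(G_i)+1 .
\]
If the centre of $w$ on the resolution lies in $\widetilde X$, it lies in
some $G_i$ which meets $\widetilde X$. The sum is then at least
$b_i\ge\mld(X,p)$. Otherwise $\sum_ic_iw(G_i)=w(f)\ge m$, and the sum is at
least $m\min_i(b_i/c_i)$. This exceeds $\mld(X,p)$ for all large $m$,
independently of $G$.
\end{proof}

\subsection{Finite monodromy}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $m$ be a positive multiple of the order of $\varphi$. By
Proposition~\ref{prop:product}, the link of $\cX_m$ is $\Sigma(M)$.
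Recollection~\ref{rec:GS} and the hypothesis on $c_1(M)$ allow us to apply
Propositions~\ref{prop:lower} and~\ref{prop:upper}. They give
\[
 d\le\hmi(\Sigma(M))\le2d-k .
\]
By Recollection~\ref{rec:McLean}, $\cX_m$ is $\QQ$-Gorenstein and
\begin{equation}\label{eq:total}
 \frac d2\le\mld(\cX_m,p)-1\le d-\frac k2 .
\end{equation}
Replace $\cX$ by one such base change. The smoothing is now
$\QQ$-Gorenstein, and \eqref{eq:total} holds for every $m\ge1$. Adjunction
shows that $X$ is $\QQ$-Gorenstein.

Lemma~\ref{lem:basechange}(1) gives $A_X(E)\ge d/2$ for every divisor $E$
with centre $p$. This is the lower bound in \eqref{eq:main}, and it shows
that $X$ is klt. The upper bound now follows from
Lemma~\ref{lem:basechange}(2) and \eqref{eq:total}.
\end{proof}

\subsection{Surfaces and threefolds}
In these dimensions Theorem~\ref{thm:A} reduces the question to
hypersurfaces. We recall the two results needed to finish the argument.

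\begin{recollection}[{\cite[(3.2), (6.4)]{Rei87}}]\label{rec:terminal}
The index-one cover of a terminal threefold point of index $r$ is smooth or
has an isolated hypersurface singularity. If $r>1$, the quotient of a
general $\boldsymbol\mu_r$-equivariant deformation of this cover has at
least one singular point, of cyclic quotient type.
\end{recollection}

\begin{recollection}[{\cite[Thm.~1.2]{BGZ19}}]\label{rec:BGZ}
If a closed connected contact manifold of dimension $2n-1\ge5$ has a
subcritical Stein filling, then every exact filling $V$ of it has
$H_n(V;\ZZ)=0$.
\end{recollection}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $\varphi$ has finite order. In case (2), Theorem~\ref{thm:A}
with $k=d$ gives $\mld(X,p)=d/2$. The log discrepancies of a Gorenstein
singularity are integers, so $d$ is even. This is a contradiction.

In case (1), make a base change so that $\varphi=1$. By \eqref{eq:total},
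$\cX$ is terminal. If $d=2$, Theorem~\ref{thm:A} says that $X$ is canonical.
It is therefore a Du Val singularity, and in particular a hypersurface.

If $d=3$, then $X$ is terminal. Let $\cX^+\to\cX$ be the index-one cover.
It is canonical, hence Cohen--Macaulay. Its central fibre is Cohen--Macaulay
and smooth away from one point, hence normal. By adjunction this fibre is
the index-one cover $X^+$ of $X$. Thus $\cX$ is the quotient of an
equivariant deformation of the hypersurface $X^+$. The equivariant
semiuniversal base of $X^+$ is smooth, being the fixed locus of a finite
group on a smooth base. Smoothness of the quotient fibre is an open
condition on this base. Since $\cX$ is a smoothing,
Recollection~\ref{rec:terminal} forces the index to be one. So $X$ is again
a hypersurface.

Every deformation of an isolated hypersurface singularity is embedded.
Write $\cX=\{g(x)+t\,g_1(x,t)=0\}$, where $g$ vanishes to order at least
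two. Then
\[
 \cX_2=\{g(x)+s^2g_1(x,s^2)=0\}
\]
is a hypersurface of dimension $d+1$ with an isolated singular point. Its
Milnor fibre is an exact filling of its link and has $b_{d+1}>0$. By
Proposition~\ref{prop:product}, that link is $\Sigma(M)$, which has a
subcritical Stein filling. This contradicts Recollection~\ref{rec:BGZ}.
\end{proof}

\subsection{The discriminant}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The critical locus is quasi-finite over $S$ and does not dominate $S$. Its
components therefore have dimension at most $\dim S-1$. Suppose that one has
smaller dimension, and let $y$ be a point of it lying on no other component.
Apply Section~\ref{sec:definition} to the germ of $F$ at $y$. The local
discriminant $D$ has codimension at least two.

Braun proved that a klt germ has finite regional fundamental group
\cite{Bra21}. That is, $\pi_1(U_{\reg})$ is finite for suitable arbitrarily
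small neighborhoods $U$ of $F(y)$. Removing an analytic subset of
codimension at least two from a complex manifold does not change its
fundamental group. Hence $\pi_1(U_{\reg}\setminus D)$ is finite.

Choose a holomorphic arc through $F(y)$ whose noncentral points lie in
$U_{\reg}\setminus D$. It induces a smoothing of the fibre singularity at
$y$. By \eqref{eq:monodromy}, its monodromy has finite order. Its Milnor
fibre has trivial normal bundle in the smooth locus of $\cY$, and a multiple
of $K_{\cY}$ is trivial near $y$. Thus $c_1(M)$ is torsion.
Theorem~\ref{thm:A} gives (2). For $d\le3$ we have contradicted
Theorem~\ref{thm:B}(1), which proves (1).
\end{proof}

\section{Families with one singular fibre}\label{sec:examples}

\subsection{Sections of Grassmannian cones}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Write $d=4j-4$ with $j\ge2$. Let $V=\CC^{2j+1}$, and let
$\cG\subset\bigwedge^2V$ be the cone of decomposable bivectors. It is
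Gorenstein of dimension $4j-1$ and smooth away from its vertex $p$.

The alternating forms on $V$ of rank less than $2j$ form a cone of
codimension three. A general three-dimensional subspace
$B\subset\bigwedge^2V^*$ meets this cone only at zero. Every nonzero
$\beta\in B$ therefore has a one-dimensional kernel. Evaluation defines
\[
 F:\cG\longrightarrow B^*\cong\CC^3 .
\]
At a nonzero bivector supported on the plane $P\subset V$, the tangent space
of $\cG$ is $P\wedge V$. A form $\beta$ annihilates this space exactly when
$P\subset\ker\beta$. No nonzero element of $B$ does so. Hence $F$ is a
submersion away from $p$.

The central fibre $X$ consequently has dimension $d$ and is smooth away from
$p$. Since $\cG$ is Cohen--Macaulay, $F$ is flat. Its fibres are Gorenstein,
and they are normal by Serre's criterion. The fibre $X$ is the cone over a
smooth section $E$ of $\Gr(2,V)$ by three hyperplanes. Its vertex is
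singular because $E$ has degree greater than one. If $H$ is the hyperplane
class, adjunction gives
\[
 -K_E=(2j-2)H .
\]
Blowing up the vertex is a log resolution, with exceptional divisor $E$ of
log discrepancy $2j-2$. Thus $\mld(X,p)=2j-2=d/2$. Finally, a punctured ball
in $\CC^3$ is simply connected, so the homomorphism \eqref{eq:monodromy} is
trivial.
\end{proof}

For $j=2$, the fibre $X$ is the cone over the quintic del Pezzo threefold
$E$. Its Milnor fibre has the homotopy type of $E'\setminus E$, where $E'$
is the quintic del Pezzo fourfold. Since $b_4(E')=2$ and $b_2(E)=1$, the
Gysin sequence gives $H^4(M;\QQ)\ne0$. Hence $k=4$, and both inequalities in
\eqref{eq:main} are equalities.

\subsection{The hypothesis on the canonical class}\label{sec:scroll}
The classical deformation of the cone over a twisted cubic shows that the
hypothesis on $c_1(M)$ is needed already for surfaces. Let $\cY$ be the
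Cohen--Macaulay fourfold of $2\times3$ matrices of rank at most one, and put
\[
 F=(x_{12}-x_{21},\ x_{13}-x_{22}):\cY\longrightarrow\CC^2 .
\]
A linear form annihilates the tangent space at a nonzero point of $\cY$ only
if its coefficient matrix has rank at most one. The linear combinations of
the components of $F$ have coefficient matrices
\[
 \begin{pmatrix}0&a&b\\-a&-b&0\end{pmatrix},
\]
which have rank two unless $a=b=0$. Thus $F$ is flat and its only critical
point is the vertex. The central fibre is the cone over the twisted cubic.
Every line through the origin of $\CC^2$ induces a smoothing of it with
trivial monodromy. Here $K_{\cY}$ is not $\QQ$-Cartier, because the
canonical class of $\PP^1\times\PP^2$ is not proportional to the Segre
polarization.

\end{document}
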